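# Half the rank suffices: multipliers, waves and Riesz transforms on Iwasawa groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the sharp low-frequency threshold in the Mihlin–Hörmander theorem on $L^p$, $1<p<\infty$, for the distinguished Laplacian of every Iwasawa $AN$ group. It is half the rank, rather than half the pseudo-dimension. On the $ax+b$ groups this replaces the Hebisch–Steger exponent $3/2$ by $1/2$. The same estimate gives the exact long-time $L^p$ growth of spectrally localized waves, and the boundedness of the Riesz transforms in arbitrary rank.

## 1. Results

Let $G$ be a connected noncompact semisimple Lie group with finite centre, and let $S\cong G/K$ be its solvable Iwasawa subgroup. Write $n$ for the dimension of $S$, $\ell$ for the rank, $d$ for the number of indivisible positive roots, and $\nu=\ell+2d$ for the pseudo-dimension. The $ax+b$ groups have $\ell=1$ and $\nu=3$.

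The distinguished Laplacian is $L=-\sum X_i^2$, where $(X_i)$ is a left-invariant orthonormal frame. We use right Haar measure, and write $\|T\|_p$ for the operator norm on $L^p(S)$. Fix $\eta_0\in C_c^\infty(0,\infty)$ equal to $1$ on $[1/2,2]$, and put
$$\|F\|_{s_0,s_\infty}=\sup_{0<t\le1}\|\eta_0F(t\cdot)\|_{H^{s_0}}+\sup_{t\ge1}\|\eta_0F(t\cdot)\|_{H^{s_\infty}}.$$

**Multipliers.** Multiplier theorems for $L$ go back to Hebisch [H] and Cowling–Giulini–Hulanicki–Mauceri [CGHM]. In arbitrary rank, the best known order of smoothness is $\max(n,\nu)/2+\varepsilon$, due to Sikora [Si] (see the account in [KuS]). On the $ax+b$ groups, Hebisch and Steger [HS] require $s_0>3/2$ and $s_\infty>\max(n,3)/2$. The condition $s_0>3/2$ persists in [MT, Va, MOV, MP]. These results rest on $L^1$ kernel bounds and also give weak type $(1,1)$.

Transference shows only that $s_0\ge\ell/2$ is necessary. We close this gap for every $S$.

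**Theorem A.** *Let $s_0>\ell/2$ and $s_\infty>n/2$. If $\ell\ge2$, assume also $s_\infty>\nu/2$. Then*
$$\|F(\sqrt L)\|_p\lesssim\|F\|_{s_0,s_\infty}\qquad\text{for all }1<p<\infty .$$
*The thresholds $\ell/2$ and $n/2$ cannot be lowered.*

For $SL(k,\mathbb R)$, the low-frequency threshold drops from $(k^2-1)/2$ to $(k-1)/2$. For the affine group of the line, the pair $(3/2,3/2)$ of [HS] becomes the sharp pair $(1/2,1)$.

**Waves.** The known $L^p$ growth bound is $t^{2|1/p-1/2|}$ in rank one [MT, WY, WYZ]. In higher rank it is $t^{(\nu-1)|1/p-1/2|}$, up to logarithms [KuS]. Akylzhanov, Kuznetsova, Ruzhansky and Zhang [AKRZ] proved that the first bound is sharp at $p=1$ on the $ax+b$ groups. Neither bound is sharp for any $p\in(1,\infty)\setminus\{2\}$.

**Theorem B.** *If $0\ne\psi\in C_c^\infty(\mathbb R)$ is even and $1<p<\infty$, then*
$$\|\psi(\sqrt L)\cos(t\sqrt L)\|_p\asymp t^{\ell|1/p-1/2|}\qquad(t\to\infty).$$

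**Riesz transforms.** On the $ax+b$ groups, boundedness is due to [HS] for $p\le2$ and to Martini [M] for $p>2$. Martini asked about extensions to other symmetric spaces. Liu and Martini [LM] treated Damek–Ricci spaces, hence rank one.

**Theorem C.** *In every rank, $X_iL^{-1/2}$ is bounded on $L^p(S)$ for $1<p<\infty$.*

Here novelty is claimed only for $p>2$ and $\ell\ge2$. For Laplace–Beltrami operators, the range $p\le2$ was recently settled on all complete manifolds [CJLL], and the range $p>2$ under a hypothesis on the heat semigroup [CDLY]. We use neither result.

We prove no endpoint estimate at $p=1$. When $\ell\ge2$ and $\nu>n$, the *high*-frequency threshold remains undetermined between $n/2$ and $\nu/2$.

**Method.** The idea of [AKRZ] is to write the kernel as a power of the modular function times a radial function, and to isolate the exact leading term at infinity. That term has equal mass at about $t$ scales, which gives the $L^1$ norm $t$.

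We isolate the leading term too, but keep its cancellation. It is a Knapp–Stein intertwining operator, hence a product of singular integrals, so the scales do not add up when $1<p<\infty$. Proposition 2 makes this exact in every rank. The use of weights to obtain square-function bounds is inspired by [M].

## 2. Preliminaries

Let $G=KAN$, let $M$ be the centralizer of $A$ in $K$, and let $W$ be the Weyl group. Put $V=\bar N$ and take $S=VA$. Write
$$x=ve^u,\qquad y^u=e^uye^{-u},\qquad \delta(x)=e^{2\rho(u)},\qquad \varpi(\lambda)=\prod_\alpha\langle\alpha,\lambda\rangle,$$
where the product runs over the $d$ indivisible positive roots. Right Haar measure is $dv\,du$, and Riemannian measure is $\delta\,dv\,du$.

### Spherical analysis

We use the following standard facts [CGHM, GV]. One has $L=\delta^{1/2}(-\Delta_{G/K}-|\rho|^2)\delta^{-1/2}$. Thus $F(\sqrt L)$ has integral kernel
$$\delta(x)^{1/2}\delta(x')^{1/2}\kappa_F(x^{-1}x'),\qquad \kappa_F=C\int_{\mathfrak a^*}F(|\lambda|)\,\Phi_\lambda\,|\mathbf c(\lambda)|^{-2}d\lambda,\tag{1}$$
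where $\Phi_\lambda$ is the spherical function. The function $|\varpi\mathbf c|^{-1}$ is locally bounded, and
$$\|\kappa_F\|_{L^2(G/K)}^2\lesssim\int_0^\infty|F(r)|^2(1+r)^{n-1}dr.$$

If $F$ is even and $\operatorname{supp}\hat F\subset[-R,R]$, then $\kappa_F$ is supported in the ball $B_R$. The $K$-average of $\delta^{-1/2}$ is $\Phi_0$, and $\int_{B_R}\Phi_0^2\lesssim R^\nu$ for $R\ge1$. For such $F$ and $R\ge1$, Schur's test gives
$$\|F(\sqrt L)\|_p\le\int_{G/K}|\kappa_F|\Phi_0\lesssim R^{\nu/2}\|\kappa_F\|_2.\tag{2}$$
Decomposing $\hat F$ dyadically, we obtain:

**(S)** For even Schwartz $F$, the convolution kernel of $F(\sqrt L)$ is integrable, and $\|F(\sqrt L)\|_p$ is bounded by a Schwartz seminorm of $F$.

### Rank-one subgroups

For a simple root $\beta$, let $G_\beta$ be the associated rank-one subgroup. Let $K_\beta,M_\beta,V_\beta$ be its intersections with $K,M,V$. Then $V=V^\beta V_\beta$, where $V^\beta$ is built from the remaining negative roots and is normalized by $G_\beta$.

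Let $H_\beta\in\mathfrak a\cap\operatorname{Lie}G_\beta$ satisfy $\beta(H_\beta)=1$. The group $V_\beta$ has homogeneous dimension $Q=2\rho(H_\beta)$. Its standard gauge satisfies $|z^{tH_\beta}|=e^{-t}|z|$.

### Weights

Fix a basis $(Y_i)$ of $\operatorname{Lie}V$ consisting of root vectors. Let $\mathcal M_i$ be the Hardy–Littlewood maximal operator along the lines $t\mapsto v\exp(tY_i)$, and put $\mathcal M=\sum_i\mathcal M_i$.

Call $w:V\to(0,\infty)$ *admissible* if $\mathcal Mw\le C_0w$ almost everywhere. Call $w$ a *weight* if $w$ or $1/w$ is admissible. Constants will depend on $w$ only through $C_0$. Write $\|\cdot\|_w$ for the norm of $L^2(V,w\,dv)$.

A weight is uniformly in Muckenhoupt's class $A_2$ on almost every line above. By iterating line averages, the same holds on almost every coset $y'V_\beta$. In particular, $\mathcal M$ is bounded on $L^2(w)$.

For $y'\in V^\beta$ and $z\in V_\beta$, put
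$$\Omega_\beta(y'z)=(1+|\log y'|)^{-a_0}(1+|z|)^{-Q-1},$$
with $a_0$ large. Every Schwartz function on $V$ is $O(\Omega_\beta)$.

Use coordinates of the second kind $t_i$ on $V^\beta$ and on $V_\beta$. Then $\Omega_\beta\lesssim\prod_i(1+|t_i|)^{-1-1/Q}$, and conjugation by $e^u$ rescales each $t_i$. Integrating one coordinate at a time gives
$$\sup_{u\in\mathfrak a}\int_V|h(vy^u)|\,\Omega_\beta(y)\,dy\lesssim\mathcal M^{n-\ell}h(v).\tag{3}$$

## 3. A reflection formula for the spherical vector

For $\lambda\in\mathfrak a^*$, let $\pi_\lambda$ act by left translation on functions satisfying
$$\xi(gme^un')=e^{-(\rho+i\lambda)(u)}\xi(g)\qquad(m\in M,\ n'\in N).$$
Restriction to $V$ realizes $\pi_\lambda$ unitarily on $L^2(V)$. Let $e_\lambda$ be the $K$-fixed vector with $e_\lambda(1)=1$, and normalize $dv$ so that it has norm one. Then $\Phi_\lambda(g)=\langle\pi_\lambda(g)e_\lambda,e_\lambda\rangle$.

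We use three classical facts [Ko; KnS; Kn, Chapters VII and XIV].

**(I1)** Each $\pi_\lambda$ is irreducible. For $\sigma\in W$ there is a unique unitary intertwiner $J(\sigma,\lambda):\pi_\lambda\to\pi_{\sigma\lambda}$ sending $e_\lambda$ to $e_{\sigma\lambda}$. By uniqueness, these operators satisfy the cocycle identity, and $J(\sigma,\lambda)=1$ if $\sigma\lambda=\lambda$.

**(I2)** Let $\beta$ be simple and put $\tau=\lambda(H_\beta)$. For $y'\in V^\beta$, the *fibre* $g\mapsto\xi(y'g)$, $g\in G_\beta$, belongs to the principal series $\pi^\beta_\tau$ of $G_\beta$. The operator $J(s_\beta,\lambda)$ acts on each fibre by the analytic continuation of
$$\mathcal J_\tau\xi(g)=\mathbf c_\beta(\tau)^{-1}\int_{V_\beta}\xi(g\dot s z)\,dz,$$
where $\dot s\in K_\beta$ represents $s_\beta$. As an operator on $C^\infty(K_\beta/M_\beta)$, $\mathcal J_\tau$ depends smoothly on $\tau\in\mathbb R$.

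**(I3)** On $L^2(V_\beta)$, $\mathcal J_\tau$ is a right convolution. Away from the identity its kernel is $C\mathbf c_\beta(\tau)^{-1}|z|^{-Q+2i\tau}$. The function $\mathbf c_\beta^{-1}$ is locally bounded on $\mathbb R$.

Thus $\mathcal J_\tau$ is a Calderón–Zygmund operator, uniformly for bounded $\tau$. Apply $A_2$ theory on each coset $y'V_\beta$, and write $\sigma$ as a product of simple reflections. For every weight $w$ we get
$$\|J(\sigma,\lambda)h\|_w\lesssim\|h\|_w,\qquad\text{uniformly for bounded }\lambda.\tag{4}$$

Fix a closed ball $B\subset\mathfrak a^*$ centred at $0$. On families $\phi=(\phi(\lambda))_{\lambda\in B}$ of vectors, define
$$(\pi(g)\phi)(\lambda)=\pi_\lambda(g)\phi(\lambda),\qquad (J_\sigma\phi)(\lambda)=J(\sigma,\sigma^{-1}\lambda)\phi(\sigma^{-1}\lambda).$$
The $J_\sigma$ form an action of $W$ commuting with $\pi(G)$. Put
$$J_\beta=J_{s_\beta},\qquad D_\beta=\tau^{-1}(1-J_\beta).$$
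Identities involving $D_\beta$ are understood off the walls. Let
$$\mathcal G=C^\infty(B;\mathcal S(V)),\qquad \mathcal G_\beta=C^\infty\big(B;\mathcal S(V^\beta;C^\infty(K_\beta/M_\beta))\big).$$
Elements of $\mathcal G_\beta$ define families through their fibres.

The sphere $K_\beta/M_\beta$ is $V_\beta\cup\{\infty\}$, and $z\mapsto\dot sz$ is a chart at $\infty$. Schwartz functions on $V_\beta$ are exactly the smooth vectors that are *flat*, meaning that they vanish to infinite order at $\infty$. Hence $\mathcal G$ is the closed subspace of flat elements of $\mathcal G_\beta$. An element of $\mathcal G_\beta$ that merely vanishes at $\infty$ is $O(\Omega_\beta)$ on $V$.

The group $K_\beta$ acts continuously on $\mathcal G_\beta$, because it normalizes $V^\beta$. The operator $J_\beta$ is continuous on $\mathcal G_\beta$ by (I2). So is $D_\beta$, because $J_\beta=1$ on the wall $\tau=0$.

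**Lemma 1.** *There are continuous linear maps $R_0,R_1:\mathcal G_\beta\to\mathcal G$ such that $\xi=R_0\xi+D_\beta R_1\xi$.*

*Proof.* Define
$$Z(\tau,\zeta)=\frac{i\tau}{\sinh2\pi\tau}\,e^{\zeta^2}\sin\big(\pi(\zeta-2i\tau)\big)\,\frac{\sin\pi\zeta}{\pi}\sum_{j\in\mathbb Z}\frac{e^{-j^2}}{\zeta+j}.$$
This function is smooth in $\tau$ and entire in $\zeta$, with Gaussian decay in vertical strips. For integers $j$,
$$Z(\tau,-j)=\tau,\qquad Z(\tau,2i\tau-j)=0.$$
By Fourier inversion and a shift of contour, $Z(\tau,\zeta)=\int\mu_\tau(t)e^{\zeta t}dt$, where $\mu_\tau$ and its $\tau$-derivatives decay faster than every exponential. On each fibre, put
$$\Theta\xi=\int_{\mathbb R}\mu_\tau(t)\,e^{(Q/2+i\tau)t}\,\pi^\beta_\tau(e^{tH_\beta})\xi\,dt.$$
The group action and its $\tau$-derivatives grow at most exponentially in each $C^k$ norm. Therefore $\Theta$ is continuous on $\mathcal G_\beta$.

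In the chart at $\infty$,
$$(\pi^\beta_\tau(e^{tH_\beta})\xi)(\dot sz)=e^{-(Q/2+i\tau)t}\,\xi(\dot sz^{tH_\beta}).$$
So $\Theta$ multiplies the Taylor term of homogeneous degree $j$ by $Z(\tau,-j)=\tau$. Hence $\xi_0=\tau\xi-\Theta\xi$ is flat.

Next, $\mathcal J_\tau$ intertwines $\pi^\beta_\tau$ with $\pi^\beta_{-\tau}$. The Taylor terms of $\mathcal J_\tau\Theta\xi$ are therefore those of $\mathcal J_\tau\xi$ multiplied by $Z(\tau,2i\tau-j)=0$. Hence $\xi_1=J_\beta\Theta\xi$ is flat.

Since $\tau\xi=\xi_0+J_\beta\xi_1$, we have
$$\xi+D_\beta\xi_1=\tau^{-1}(\xi_0+\xi_1).$$
The left side belongs to $\mathcal G_\beta$. It is flat for $\tau\ne0$, and by continuity for $\tau=0$. Take $R_0\xi=\xi+D_\beta\xi_1$ and $R_1\xi=-\xi_1$. ∎

Write $\mathbf e=(e_\lambda)_{\lambda\in B}$ and $\mathcal A=\sum_\sigma\operatorname{sgn}(\sigma)J_\sigma$.

**Proposition 2.** *There are $\phi_*,\phi_\sigma\in\mathcal G$, with each $\phi_\sigma$ vanishing at $\lambda=0$, such that*
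$$\varpi\,\mathbf e=\mathcal A\phi_*+\sum_{\sigma\in W}J_\sigma\phi_\sigma .$$

*Proof.* Let $s_{\beta_1}\cdots s_{\beta_d}$ be a reduced expression for the longest element of $W$, and let $P=MAN$. Each $K_\beta P$ is a parabolic subgroup. Their product along this word is $K_{\beta_1}\cdots K_{\beta_d}P$. This set is closed and contains the open Bruhat cell, so it equals $G$.

Thus $\prod_iK_{\beta_i}\to K/M$ is onto. Using a Borel section, lift the invariant probability measure of $K/M$ to $\prod_iK_{\beta_i}$.

Take $\phi=\eta\,\mathbf e\in\mathcal G$, where $\eta\in C_c^\infty(V)$ is invariant under conjugation by $M$ and $\int\eta|e_0|^2=1$. Then $\phi$ is $M$-fixed, and $\int_{K/M}\pi(k)\phi\,dk=\mathbf e$.

Apply $\pi(k_d),\dots,\pi(k_1)$ to $\phi$ in turn, with $k_i\in K_{\beta_i}$, and use Lemma 1 after each step. Every $D_\beta$ commutes with $\pi(G)$, so
$$\pi(k_1\cdots k_d)\phi=\sum_\omega D_\omega\,\phi_\omega(k_1,\dots,k_d).$$
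Here $D_\omega$ is a product of $|\omega|\le d$ operators $D_\beta$, and $\phi_\omega$ is continuous with values in $\mathcal G$. Integration gives
$$\mathbf e=\sum_\omega D_\omega\phi_\omega,\qquad\phi_\omega\in\mathcal G.$$

Expand $D_\omega=\sum_\sigma c_\sigma J_\sigma$. The coefficients $c_\sigma$ are rational, homogeneous of degree $-|\omega|$, and have poles only on walls. The scalar operator
$$f\mapsto\sum_\sigma c_\sigma(\lambda)f(\sigma^{-1}\lambda)$$
is the corresponding product of Bernstein–Gelfand–Gelfand–Demazure divided differences. It therefore preserves $C^\infty(\mathfrak a^*)$.

Let $\lambda_0$ lie on exactly one wall $\alpha^\perp$, so that its stabilizer is $\{1,s_\alpha\}$. Take $f$ supported near $\sigma^{-1}\lambda_0$ and locally equal first to $1$, then to $\langle\alpha,\sigma\,\cdot\,\rangle$. It follows that
$$c_\sigma+c_{s_\alpha\sigma}\qquad\text{and}\qquad\langle\alpha,\lambda\rangle(c_\sigma-c_{s_\alpha\sigma})$$
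are smooth near $\lambda_0$. So all poles are simple, and $\varpi c_\sigma$ is a homogeneous polynomial of degree $d-|\omega|$.

If $|\omega|<d$, these polynomials vanish at $0$. Moving them to the right of $J_\sigma$ gives terms of the form $J_\sigma\phi_\sigma$. If $|\omega|=d$, they are constants, and smoothness of $c_\sigma+c_{s_\alpha\sigma}$ forces $c_{s_\alpha\sigma}=-c_\sigma$. In that case $\varpi D_\omega$ is a multiple of $\mathcal A$. ∎

Extend $\rho$ and $\lambda$ by zero on $\operatorname{Lie}V$. For $X\in\operatorname{Lie}S$, write $X\cdot\phi=(d\pi(X)+\rho(X))\phi$.

**Corollary 3.** *One has $\varpi\,X\cdot\mathbf e=\sum_\sigma J_\sigma\xi_\sigma$, where $|\xi_\sigma(\lambda,y)|\lesssim|\lambda|\sum_\beta\Omega_\beta(y)$.*

*Proof.* The operation $X\cdot$ preserves $\mathcal G$ and commutes with the $J_\sigma$. The families $X\cdot\phi_\sigma$ vanish at $\lambda=0$, so they satisfy the required bound.

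The action of $S$ on $L^2(V)$ is
$$\pi_\lambda(ve^u)\phi(y)=e^{(\rho+i\lambda)(u)}\phi\big((v^{-1}y)^{-u}\big).$$
Hence $X\cdot\phi_*=i\lambda(X)\phi_*+\operatorname{div}(\phi_*Z_X)$ for a polynomial vector field $Z_X$. The first term again satisfies the bound.

Expand $Z_X$ in left-invariant fields, and recall that the simple root spaces generate $\operatorname{Lie}V$. The divergence becomes a finite sum of left-invariant derivatives $Y\phi$, with $\phi\in\mathcal G$, $Y\in\mathfrak g_{-\beta}$ and $\beta$ simple.

Such a derivative has integral zero on every coset $y'V_\beta$. By (I2) with $g=\dot s$, the family $J_\beta Y\phi$ vanishes at $\infty$. So does $D_\beta Y\phi\in\mathcal G_\beta$, which is therefore $O(\Omega_\beta)$. Finally,
$$\mathcal AY\phi=\tfrac12\mathcal A(1-J_\beta)Y\phi=\tfrac12\mathcal A(\tau D_\beta Y\phi).\qquad∎$$

## 4. Weighted estimates

Write $f_u(v)=f(ve^u)$. In this section $f$ is bounded and compactly supported.

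**Proposition 4.** *Let $w$ be a weight, and let $F$ be a bounded Borel function supported in $[0,b]$. The following hold, with constants depending on $b$.*

*(a) For $g=F(\sqrt L)f$,*
$$\int_V\Big(\int_{\mathfrak a}|g_u|^2du+\sup_u|g_u|^2\Big)w\,dv\lesssim\|F\|_\infty^2\int\|f_u\|_w^2\,du.$$

*(b) For the same $g$,*
$$\sup_u\|g_u\|_w^2\lesssim\int_{\mathfrak a^*}|F(|\lambda|)|^2d\lambda\int\|f_u\|_w^2\,du.$$

*(c) If $T$ is $XF(\sqrt L)$ or its adjoint, with $X\in\operatorname{Lie}S$, then*
$$\sup_u\|(Tf)_u\|_w\lesssim\int_{\mathfrak a^*}|\lambda|\,|F(|\lambda|)|\,d\lambda\int\|f_u\|_w\,du.$$

*Proof.* Let $B$ have radius $b+1$. Let $\chi$ be a smooth radial cutoff supported inside $B$ and equal to $1$ for $|\lambda|\le b$. For $h\in L^2(B\times V)$, define
$$\mathcal P_\phi h(x)=\delta(x)^{1/2}\int_B\langle h(\lambda),\pi_\lambda(x)\phi(\lambda)\rangle\,d\lambda=\int_Be^{-i\lambda(u)}\int_Vh(\lambda,vy^u)\,\overline{\phi(\lambda,y)}\,dy\,d\lambda .$$
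Then $\mathcal P_{J_\sigma\phi}=\mathcal P_\phi J_\sigma^{-1}$ and $X\mathcal P_\phi=\mathcal P_{X\cdot\phi}$. Put $\mathcal P=\mathcal P_{\chi\varpi\mathbf e}$.

Let $\hat h(u,v)=\int_B e^{-i\lambda(u)}h(\lambda,v)\,d\lambda$. For $\phi\in\mathcal G$, Fourier inversion in $\lambda$ and (3) give
$$|\mathcal P_{\chi\phi}h(ve^u)|\lesssim\int_{\mathfrak a}(1+|u-u'|)^{-\ell-1}\,\mathcal M^{n-\ell}\big[\hat h(u',\cdot)\big](v)\,du'.$$
Combine Young's inequality, the boundedness of $\mathcal M$ on $L^2(w)$, and Plancherel's theorem. By Proposition 2 and (4),
$$\int_V\Big(\int|(\mathcal Ph)_u|^2du+\sup_u|(\mathcal Ph)_u|^2\Big)w\,dv\lesssim\int\|h(\lambda)\|_w^2\,d\lambda.\tag{5}$$
Applying (3) and (4) for each fixed $\lambda$ instead, Proposition 2 and Corollary 3 give
$$\|(\mathcal Ph)_u\|_w\lesssim\int\|h(\lambda)\|_w\,d\lambda,\qquad\|(X\mathcal Ph)_u\|_w\lesssim\int|\lambda|\,\|h(\lambda)\|_w\,d\lambda.\tag{6}$$
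These bounds also hold for $1/w$. By duality,
$$\int\|\mathcal P^*f(\lambda)\|_w^2\,d\lambda\lesssim\int\|f_u\|_w^2\,du,\qquad\sup_\lambda\|\mathcal P^*f(\lambda)\|_w\lesssim\int\|f_u\|_w\,du.\tag{7}$$

Comparing kernels with (1), we find
$$F(\sqrt L)=\mathcal P\,m\,\mathcal P^*,\qquad m(\lambda)=CF(|\lambda|)\,|\varpi\mathbf c(\lambda)|^{-2}=O\big(|F(|\lambda|)|\big).$$
Now (5) and (7) give (a), while (6) and (7) give (b) and (c). The adjoint case of (c) follows by duality from the estimate for $1/w$. ∎

When $n=2$, we need the dependence on $b$ in (b). Consider $\mathsf H=-\partial_x^2+e^{2x}$ on $\mathbb R$. By the Kontorovich–Lebedev expansion, $F(\sqrt{\mathsf H})$ has kernel
$$k(x,x')=\int_0^\infty F(r)\Psi_r(x)\Psi_r(x')\,dr,\qquad\Psi_r(x)=\pi^{-1}(2r\sinh\pi r)^{1/2}K_{ir}(e^x).$$
The power series of $K_{ir}$ gives, uniformly for $r>0$ and $x\le0$,
$$\Psi_r(x)=\sqrt{2/\pi}\,\cos(rx+\gamma(r))+O(e^{2x}),\tag{8}$$
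with $\gamma$ smooth on $(0,\infty)$.

The energy $\Psi_r'^2+(r^2-e^{2x})\Psi_r^2$ has derivative $-2e^{2x}\Psi_r^2$, and decreases from $2r^2/\pi$ to $0$. Hence $\Psi_r^2\le4/\pi$ where $e^{2x}\le r^2/2$. On the remaining half-line, $\int\Psi_r^2\le2/\pi$. Using also Caccioppoli's inequality, we get for every unit interval $I$
$$\int_I\Psi_r^2\lesssim1,\qquad\int_I\Psi_r'^2\lesssim1+r^2.\tag{9}$$

**Lemma 5.** *If $n=2$, $b\ge1$, $0<\varepsilon<1$ and $w$ is admissible, then Proposition 4(b) holds with constant $C_\varepsilon b^{1+\varepsilon}$.*

*Proof.* After rescaling the metric, $L=-\partial_u^2-e^{-2u}\partial_v^2$. The map $f\mapsto(F(\sqrt L)f)_u$ is a Fourier multiplier in $v$, with $L^2(\mathbb R)$-valued symbol
$$m(\xi)=k\big(\log|\xi|-u,\ \log|\xi|-\cdot\,\big).$$
Localize $m$ smoothly to $|\xi|\sim2^i$ and rescale to unit size. By (9) and $\|g'\|_2\le\|\mathsf H^{1/2}g\|_2$, the resulting piece has $L^2$ norm $\lesssim\|F\|_2$ and $H^1$ norm $\lesssim b\|F\|_2$. Its $H^s$ norm, with $s=(1+\varepsilon)/2$, is thus $\lesssim b^s\|F\|_2$.

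Let $\Delta_i$ and $\tilde\Delta_i$ be smooth Littlewood–Paley operators in $v$ with $\Delta_i\tilde\Delta_i=\Delta_i$. Cauchy–Schwarz gives
$$|\Delta_i(F(\sqrt L)f)_u|^2\lesssim b^{2s}\|F\|_2^2\;\;\omega_i*\!\int|\tilde\Delta_if_{u'}|^2du',\qquad\omega_i(v)=2^i(1+2^i|v|)^{-2s}.$$
Since $2s>1$, we have $\omega_i*w\lesssim w$. Integrate against $w$, sum over $i$, and use the two-sided Littlewood–Paley inequality on $L^2(w)$ for $w\in A_2$ [Ku]. ∎

## 5. Proof of Theorem A

By duality, assume $p>2$. Write $[T_j]_p$ for the norm of $(f_j)\mapsto(T_jf_j)$ on $L^p(S;\ell^2)$.

### Two reductions

Let $\mathcal M_{\mathfrak a}$ be the Hardy–Littlewood operator in $u$. Let $C_0$ be twice the norm of $\mathcal N=\mathcal M+\mathcal M_{\mathfrak a}$ on $L^{(p/2)'}(S)$. Call $w>0$ an *$S$-weight* if $\mathcal Nw\le C_0w$.

Every positive $w_0\in L^{(p/2)'}$ is dominated by the $S$-weight $\sum_{k\ge0}C_0^{-k}\mathcal N^kw_0$, whose norm is at most twice that of $w_0$. This is Rubio de Francia's algorithm. By duality it gives:

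**(R1)** If all $T_j$ have norm at most $C_1$ on $L^2(S,w)$ for every $S$-weight $w$, then $[T_j]_p\lesssim C_1$.

Tile $\mathfrak a$ by cubes $I$ of side $R$, and put
$$T^{\langle R\rangle}=\sum_I1_{V\times I}\,T\,1_{V\times3I}.$$
Then $\|T^{\langle R\rangle}\|_p\lesssim\|T\|_p$. The projection $S\to\mathfrak a$ is $1$-Lipschitz, so $T=T^{\langle R\rangle}$ whenever $T$ propagates supports by at most $R$.

**(R2)** Suppose that $\sup_u\|(Tf)_u\|_w^2\le C_1^2\int\|f_u\|_w^2du$ for all admissible $w$ and all $f$ supported in any one slab $V\times3I$. Then $T^{\langle R\rangle}$ has norm $\lesssim C_1R^{\ell/2}$ on $L^2(S,w)$ for every $S$-weight $w$.

To prove (R2), apply the hypothesis at $u$ with the admissible function $w_u$, and integrate over $u\in I$. For $u'\in3I$,
$$\int_Iw_u\,du\lesssim R^\ell(\mathcal M_{\mathfrak a}w)_{u'}\lesssim R^\ell w_{u'}.$$
Summing over $I$ gives the claim.

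### Decomposition

Put $\theta(r)=r^2e^{-r^2}$. By Cowling [C], $L$ has a bounded $H^\infty$ calculus on each $L^q$, $1<q<\infty$, in a sector of half-angle less than $\pi/2$. Khintchine's inequality then gives
$$\Big\|\Big(\sum_j|\theta(2^{-j}\sqrt L)f|^2\Big)^{1/2}\Big\|_{L^q}\lesssim\|f\|_{L^q}.$$

Let $\|F\|_{s_0,s_\infty}=1$. For $r>0$, write $F(r)=\sum_j\theta(2^{-j}r)^2F_j(r)$. Here $F_j$ is even and supported in $2^{j-1}\le|r|\le2^{j+1}$. It satisfies $\|F_j(2^j\cdot)\|_{H^s}\lesssim1$, with $s=s_0$ for $j\le0$ and $s=s_\infty$ for $j>0$. The square-function bounds for $q=p$ and $q=p'$ give
$$\|F(\sqrt L)\|_p\lesssim[F_j(\sqrt L)]_p.$$

A smooth dyadic partition of $\hat F_j$ gives $F_j=\sum_{m\ge0}F_{j,m}$, with uniform convergence since $s>1/2$. The pieces have these properties:

- $\operatorname{supp}\hat F_{j,m}\subset[-R,R]$, where $R=2^{m-j}$;
- $\|F_{j,m}(2^j\cdot)\|_2\lesssim2^{-ms}$;
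- outside $[-3,3]$, every Schwartz seminorm of $F_{j,m}(2^j\cdot)$ is $O(2^{-am})$ for every $a$.

It suffices to prove $[F_{j,m}(\sqrt L)]_p\lesssim2^{-cm}$ for some $c>0$, where $m$ is fixed and $j$ varies. Fix an even $\eta\in C_c^\infty(-4,4)$ equal to $1$ on $[-3,3]$.

**Case $j\le0$.** The function $(1-\eta)F_{j,m}$ is $O(R^{-a})$ in every Schwartz seminorm, for every $a$. By (S),
$$F_{j,m}(\sqrt L)=(\eta F_{j,m})(\sqrt L)^{\langle R\rangle}+O(R^{-a})$$
in operator norm on $L^p$. The errors sum over $j\le0$ to $O(2^{-am})$.

We have $\int|F_{j,m}(|\lambda|)|^2d\lambda\lesssim2^{j\ell-2ms_0}$. By Proposition 4(b), (R2) and (R1), the main terms contribute at most a constant times
$$R^{\ell/2}\,2^{j\ell/2-ms_0}=2^{m(\ell/2-s_0)}.$$

**Case $j>m$.** Now $R<1$, and $\|\kappa_{F_{j,m}}\|_2\lesssim2^{jn/2-ms_\infty}$. Cauchy–Schwarz gives
$$|F_{j,m}(\sqrt L)f(x)|^2\lesssim\|\kappa_{F_{j,m}}\|_2^2\int_{B_R}|f(xy)|^2dy.$$
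The ball $B_R$ lies in a coordinate box of side $O(R)$. So an $S$-weight satisfies $\int_{B_R}w(xy^{-1})\,dy\lesssim R^nw(x)$. By (R1), these terms contribute $O(2^{m(n/2-s_\infty)})$.

**Case $0<j\le m$.** There are $m$ terms. By (2), each has norm at most a constant times
$$2^{(m-j)\nu/2+jn/2-ms_\infty}\le2^{m(\max(n,\nu)/2-s_\infty)}.$$
This suffices unless $\ell=1$ and $n=2$. In that case, remove $(1-\eta(2^{-j}\cdot))F_{j,m}$ using (S), and apply Lemma 5 with $b=2^{j+2}$. By (R2) and (R1), the norm is at most a constant times
$$R^{1/2}\,2^{j(1+\varepsilon)/2}\,2^{j/2-ms_\infty}\le2^{m(1+\varepsilon/2-s_\infty)}.$$
Choosing $\varepsilon$ small completes the proof of the estimate.

### Sharpness

The group $S$ is amenable. So transferring an integrable convolution kernel to a measure-preserving action of $S$ does not increase its $L^p$ operator norm [CW]. The action on $V\backslash S=\mathfrak a$ gives, for even Schwartz $F$,
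$$\|F(\sqrt{-\Delta_{\mathfrak a}})\|_{L^p(\mathfrak a)\to L^p(\mathfrak a)}\le\|F(\sqrt L)\|_p.$$

Take $F(r)=\eta_1(|r|)e^{itr^2}$, with $0\neq\eta_1\in C_c^\infty(0,\inf\operatorname{supp}\eta_0)$. Then $\|F\|_{s_0,s_\infty}\lesssim t^{s_0}$ for $t\ge1$. The Euclidean kernel has constant $L^2$ norm and is $O(t^{-\ell/2})$. Hence its $L^p$ norm is $\gtrsim t^{\ell(1/p-1/2)}$ for $p<2$.

This kernel is the image of a fixed Schwartz function, so $s_0\ge\ell(1/p-1/2)$. Letting $p\to1$ gives $s_0\ge\ell/2$. The necessity of $s_\infty\ge n/2$ is the classical consequence of transplantation to $\mathbb R^n$ [KST]. ∎

## 6. Proof of Theorem B

Let $F(r)=\psi(r)\cos(tr)$. The operator $F(\sqrt L)$ has the same norm on $L^p$ and $L^{p'}$. The case $p=2$ follows from the spectral theorem.

**Upper bound, $p>2$.** Put $R=3t$. Up to an error that is $O(t^{-a})$ in every Schwartz seminorm, $\hat F$ is supported in $[-R,R]$. By (S), it suffices to bound $F(\sqrt L)^{\langle R\rangle}$.

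Let $f$ be supported in $V\times3I$. Proposition 4(a), Rubio de Francia's algorithm on $V$, and Hölder's inequality in $u$ give
$$\|F(\sqrt L)f\|_{L^p(S)}\lesssim\|f\|_{L^p(V;L^2(\mathfrak a))}\lesssim R^{\ell(1/2-1/p)}\|f\|_{L^p(S)}.$$
Now sum the $p$-th powers over $I$.

**Lower bound, $p<2$.** As in [AKRZ], we isolate a nonvanishing far-field wave. Fix a simple root $\beta$ and rescale so that $|\beta|=1$. Write $u=(x,u')$, with $x=-\beta(u)$ and $u'\in\ker\beta$.

A unit linear form on $\mathfrak g_{-\beta}$, extended by zero on the other root spaces, defines a homomorphism $z:V\to\mathbb R$. The formula
$$(\vartheta,u)\cdot ye^{\tilde u}=(\vartheta+e^xz(y),\ u+\tilde u)$$
defines a measure-preserving right action of $S$ on $(\mathbb R/2\pi\mathbb Z)\times\mathfrak a$. It carries $L$ to $-\Delta_{\mathfrak a}-e^{2x}\partial_\vartheta^2$.

Consider the $\asymp t$ Fourier modes $e^{i2^j\vartheta}$ with $0\le j\log2\le t/8$. After one common translation in $x$, the operator acts on these modes as
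$$\mathsf H_j=-\Delta_{\mathfrak a}+e^{2(x-b_j)},\qquad b_j=t/4-j\log2\in[t/8,t/4].$$
Transference and Zygmund's inequality for lacunary series give, for a fixed Schwartz function $g$ on $\mathfrak a$,
$$\Big\|\Big(\sum_j|F(\sqrt{\mathsf H_j})g|^2\Big)^{1/2}\Big\|_{L^p}\lesssim t^{1/2}\|F(\sqrt L)\|_p.\tag{10}$$
The same bound holds with every $\mathsf H_j$ replaced by $-\Delta_{\mathfrak a}$.

Choose $r_0>0$ with $\psi(r_0)\ne0$. Take $\hat g\neq0$ smooth and supported in a small ball around $(r_0,0)$. Insert (8) into the eigenfunction expansion, using (9) and the rapid decay of $g$ for the part $x'>b_j/2$ of the input. Uniformly for $x\le0$, and for every $a$,
$$F(\sqrt{\mathsf H_j})g(x,u')=F(\sqrt{-\Delta_{\mathfrak a}})g(x,u')+U(2b_j-x,u')+O(t^{-a}),$$
where $\hat U(\lambda)=F(|\lambda|)e^{-2i\gamma(\lambda_1)}\hat g(\lambda)$.

The function $U$ is a sum of two Euclidean half-waves with fixed data, travelling in opposite directions. Stationary phase and Plancherel's theorem give, for large $t$,
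$$|U(u)|\lesssim t^{-(\ell-1)/2}\big(1+\big||u|-t\big|\big)^{-2},\qquad\int_{t/2\le x\le2t,\ |u'|\le2t}|U|^2\gtrsim1.$$

Put $\Gamma(x,u')=\sum_j|U(2b_j-x,u')|^2$ and $E=\{-2t\le x\le0,\ |u'|\le2t\}$. The second estimate gives $\int_E\Gamma\gtrsim t$. On $E$, the numbers $|(2b_j-x,u')|$ are uniformly separated as $j$ varies. So the first estimate gives $\Gamma\lesssim t^{1-\ell}$ on $E$. Since $p<2$,
$$\int_E\Gamma^{p/2}\gtrsim t^{(1-\ell)(p/2-1)+1}=t^{p/2+\ell(1-p/2)}.$$
On the other hand, (10) gives $\|\Gamma^{1/2}\|_{L^p(E)}\lesssim t^{1/2}\|F(\sqrt L)\|_p+1$. Therefore $\|F(\sqrt L)\|_p\gtrsim t^{\ell(1/p-1/2)}$. ∎

## 7. Proof of Theorem C

Fix $X\in\operatorname{Lie}S$. The Bakry–Émery tensor of $L$ is left-invariant, hence bounded below. By Bakry's theorem [B], $X(1+L)^{-1/2}$ is bounded on $L^q$ for $1<q<\infty$. In particular, the norm bound in (S) also holds for $XF(\sqrt L)$.

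Choose $0\le\psi\in C_c^\infty(1/2,2)$ with $\sum_{j\in\mathbb Z}\psi(2^jr)^2=1$ for $r>0$. Put
$$\psi_j=\psi(2^j\sqrt L)\quad(j\ge1),\qquad\psi_0=\Big(1-\sum_{j\ge1}\psi_j^2\Big)^{1/2}.$$
By Theorem A and Bakry's theorem, $XL^{-1/2}\psi_0^2$ is bounded on $L^p$. It remains to treat $\sum_{j\ge1}T_j\psi_j$, where $T_j=XL^{-1/2}\psi_j$.

**Step 1: $[T_j]_q<\infty$ for $1<q<\infty$.** Let $q>2$. Decompose $\psi(2^j|r|)/|r|$ as in Section 5 into pieces $E_{j,m}$ with propagation radius $R=2^{m+j}$. Since $\psi$ is smooth,
$$\int|\lambda|\,|E_{j,m}(|\lambda|)|\,d\lambda\lesssim2^{-j\ell-am}\qquad\text{for every }a.$$
As before, the terms $(1-\eta)E_{j,m}$ give errors summable in $j$ and $m$.

For $\eta E_{j,m}$, apply Proposition 4(c), Cauchy–Schwarz on $3I$, (R2) and (R1). The resulting bound is $R^\ell2^{-j\ell-am}=2^{(\ell-a)m}$, which is summable in $m$. The same argument applies to $T_j^*$. Duality gives $q<2$, and $q=2$ is immediate.

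**Step 2: $\|\psi_kT_j\|_2\lesssim2^{-|j-k|/2}$ for $k\ge0$, $j\ge1$.** If $k\ge j$, this follows from $\|\psi_kX\|_2=\|X\psi_k\|_2\lesssim2^{-k}$.

For $k<j$ we use a translation argument in the style of Savaré [Sa]. All norms in this step are $L^2$ norms. Let $f=L^{-1/2}\psi_jg$ with $\|g\|=1$. Then $\|\nabla f\|\le1$ and $\|Lf\|\lesssim2^{-j}$.

Take $H$ in the open positive chamber, and put $f^s(x)=f(xe^{-sH})$ for $s>0$. This translation commutes with derivatives along $\mathfrak a$. For $Y\in\mathfrak g_{-\alpha}$, we have $Yf^s=e^{-s\alpha(H)}(Yf)^s$. Hence both terms on the left of the identity
$$\|\nabla(f^s-f)\|^2+\big(\|\nabla f\|^2-\|\nabla f^s\|^2\big)=2\operatorname{Re}\langle Lf,f-f^s\rangle$$
are nonnegative. The right side is $O(s2^{-j})$.

With $s=1$, the second term gives $\|Yf\|\lesssim2^{-j/2}$ for $Y\in\operatorname{Lie}V$. This proves the claim for such $X$.

For $X=H$, take $s=2^k$ and write
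$$Hf=s^{-1}(f-f^s)+s^{-1}\int_0^sH(f-f^t)\,dt.$$
Since $\|\psi_kh\|\lesssim2^k\|\nabla h\|$, we get
$$\|\psi_kHf\|\lesssim\sup_{0<t\le s}\|\nabla(f-f^t)\|\lesssim2^{(k-j)/2}.$$
Such vectors $H$ span $\mathfrak a$, so the claim holds for every $X$.

**Step 3: summation.** Section 5 gives $[\psi_k]_q<\infty$ for $1<q<\infty$. Interpolating Steps 1 and 2 yields
$$[\psi_{j+m}T_j]_p\lesssim2^{-c|m|}\qquad(m\in\mathbb Z),$$
with $c=c(p)>0$ and $\psi_k=0$ for $k<0$. Now
$$\sum_j\langle T_j\psi_jf,g\rangle=\sum_m\sum_j\langle\psi_{j+m}T_j\,\psi_jf,\ \psi_{j+m}g\rangle.$$
By Theorem A and Khintchine's inequality, the square function of $(\psi_j)$ is bounded on $L^p$ and $L^{p'}$. The right side is therefore $\lesssim\sum_m2^{-c|m|}\|f\|_{L^p}\|g\|_{L^{p'}}$. ∎
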